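\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[thm]{\bf Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lh}{\mathfrak{h}}
\newcommand{\Ll}{\mathfrak{l}}
\newcommand{\Lm}{\mathfrak{m}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\Ls}{\mathfrak{s}}
\newcommand{\La}{\mathfrak{a}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\UTZ}[1]{UT_{#1}(\Z)}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\End}{End}
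\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{A subexponential bound for matrix embeddings of\\ nilpotent groups and for Ado's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By theorems of Ado and Jennings, finite-dimensional Lie algebras of characteristic zero and finitely generated torsion-free nilpotent groups have faithful matrix representations. The best general bound on the size of the matrices has been $\Oh(2^n/\sqrt n)$, where $n$ is the dimension or the Hirsch length. We prove the subexponential bound $\exp(\Oh(n^{3/4}\log^{3/2}n))$ for all these Lie algebras and groups. In the case of groups the matrices are unitriangular and integral, and Nickel's algorithm stays within the bound when it is given a suitable Mal'cev basis.

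Both results come from a structure theorem: every complex nilpotent Lie algebra of dimension $n$ has an ideal whose codimension and nilpotency class are both $\Oh(n^{3/4}\log^{1/2}n)$. Its proof is analytic. It combines a Kempf--Ness argument with an uncertainty principle for tuples of nilpotent matrices.
\end{abstract}

\section{Introduction}

A finitely generated torsion-free nilpotent group, or $\tau$-group, is isomorphic to a group of unitriangular integer matrices \cite{Jennings}. The corresponding fact for Lie algebras is Ado's theorem: every finite-dimensional Lie algebra $\Lg$ of characteristic zero has a faithful finite-dimensional module. The least dimension of such a module is denoted by $\mu(\Lg)$. How large the matrices have to be matters for computations in nilpotent and polycyclic groups \cite{Nickel,GW}. It also lies behind the negative solution of Milnor's problem on affine structures, which rests on nilpotent Lie algebras with $\mu(\Lg)\geq\dim\Lg+2$ \cite{Benoist,BG}.

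Gul and Wei\ss\ \cite{GW} showed that the output of Nickel's embedding algorithm \cite{Nickel} can be exponentially large in the nilpotency class, and that it depends heavily on the Mal'cev basis. They asked how small it can be made by a good choice of basis and, more generally, for better bounds on the smallest representation of a $\tau$-group.

The known general upper bounds go back to a construction of Birkhoff \cite{Birkhoff}. For nilpotent $\Lg$ of dimension $n$ and class $c$, de Graaf \cite{deGraaf} obtained $\mu(\Lg)\leq\binom{n+c}{c}$, and in 1998 Burde \cite{Burde} proved $\mu(\Lg)<3\cdot2^n/\sqrt n$. The bound $\Oh(2^n/\sqrt n)$ was extended to all complex Lie algebras in \cite{BM} and to principal ideal domains of characteristic zero in \cite{Zozaya}, where it is recorded as the best one known. Closest to the present paper is the work of Moens \cite{Moens}. He showed that a complex nilpotent Lie algebra with an ideal of class $s$ and codimension $r$ satisfies $\mu(\Lg)\leq\binom{n+s}{s}\binom{n+r}{r}$, and called the least possible value of $r+s$ the \emph{nil-defect}. He also observed that filiform Lie algebras have nil-defect $\Oh(\sqrt n)$. We are not aware of an earlier bound $o(n)$ for the nil-defect of an arbitrary nilpotent Lie algebra, or of a bound $2^{o(n)}$ for $\mu(\Lg)$.

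Here we prove such bounds. Theorem~\ref{thm:ideal} states that the nil-defect of a complex nilpotent Lie algebra is $\Oh(n^{3/4}\log^{1/2}n)$. From it we derive our main results. Every Lie algebra $\Lg$ of dimension $n$ over a field of characteristic zero satisfies
\[
\mu(\Lg)\;\leq\;\exp\bigl(\Oh(n^{3/4}\log^{3/2}n)\bigr)
\]
with an absolute implied constant (Theorem~\ref{thm:ado}). Every $\tau$-group of Hirsch length $n$ embeds into $\UTZ{N}$ with $N$ bounded in the same way, and it has a Mal'cev basis for which Nickel's embedding is at most this large (Theorem~\ref{thm:groups}). We do not claim that the exponent $3/4$ is optimal.

The idea of the proof is as follows. Given a nilpotent Lie algebra acting on a space $V$, we look for a filtration of $V$ by real degrees which is short, and in which only few elements of the Lie algebra have small degree. For an optimal compromise between these two aims, an argument in the style of Kempf and Ness \cite{KN} turns the elements of small degree into a well-balanced tuple of matrices $X_1,\dots,X_r$. We then estimate $\sum\norm{[X_a^*,X_b]}^2$ in two ways. The sum is small because the $X_a$ lie in a Lie algebra of small dimension. On the other hand, many independent nilpotent matrices cannot almost commute with their adjoints. Comparing the two estimates limits the number of elements of small degree. Moment maps have been applied to nilpotent Lie algebras for other purposes, see for instance \cite{Lauret}, and real filtrations of modules which minimize a convex function appear in \cite{HKKP}.

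The two estimates are proved in Section~\ref{sec:comm} and combined in Section~\ref{sec:ideal}. The representations are constructed in Section~\ref{sec:emb}, and Section~\ref{sec:open} lists some remaining problems.

\section{Preliminaries}

Logarithms are natural, and $\N$ contains $0$. Apart from enveloping algebras and spaces of functions, vector spaces are finite-dimensional.

\subsection{Nickel's embedding}

A \emph{Mal'cev basis} of a $\tau$-group $G$ is a tuple $(a_1,\dots,a_n)$ of generators such that the subgroups $\langle a_i,\dots,a_n\rangle$ form a central series with infinite cyclic factors. The number $n$ is the Hirsch length. Every element has a unique normal form $a_1^{x_1}\cdots a_n^{x_n}$ with $x_i\in\Z$, so polynomials in $x_1,\dots,x_n$ are functions on $G$. The \emph{multiplication polynomials} $q_i\in\Q[x_1,\dots,x_n,y_1,\dots,y_n]$ are given by
\[
a_1^{x_1}\cdots a_n^{x_n}\cdot a_1^{y_1}\cdots a_n^{y_n}=a_1^{q_1}\cdots a_n^{q_n}.
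\]
The group acts on functions by $f^g(z)=f(zg^{-1})$. The coordinate functions $x_1,\dots,x_n$ generate a faithful $\Q G$-module. This is the module computed by Nickel's algorithm, and as in \cite{GW} we call the resulting representation \emph{Nickel's embedding}.

We use the Mal'cev correspondence \cite[Chapter~6]{Segal}. There is a rational nilpotent Lie algebra $\Lg$ of dimension $n$ such that $G$ is a subgroup of $\exp\Lg$ and every element of $\exp\Lg$ has a positive power in $G$.

\subsection{Filtrations}

A basis $b_1,\dots,b_d$ of a vector space $W$ together with real numbers $\nu_1,\dots,\nu_d$ defines a \emph{filtration}
\[
W^t=\operatorname{span}\{b_i : \nu_i\geq t\}\qquad(t\in\R).
\]
We define $W^{>t}$ analogously. Any basis which gives rise to the filtration in this way is called \emph{adapted}. The multiset of \emph{weights} $\nu_i$ depends only on the filtration. A subspace inherits a filtration by intersection, and its adapted bases extend to adapted bases of $W$. We also need the standard fact that any two filtrations of $W$ have a common adapted basis.

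If $V$ has a filtration with weights $v_1,v_2,\dots$, then $\End(V)$ is filtered by the spaces $\{x : xV^s\subseteq V^{s+t}\text{ for all }s\}$. With respect to an adapted basis of $V$, the matrix unit in row $i$ and column $j$ has weight $v_i-v_j$. We write $x(i,j)$ for the entries of $x$.

A \emph{grading} is a decomposition $V=\bigoplus_{t\in\R}V_t$. An operator $X$ is \emph{homogeneous of degree $w$} if $XV_t\subseteq V_{t+w}$ for all $t$. In a \emph{graded Hermitian space} the $V_t$ are required to be pairwise orthogonal.

\subsection{Tuples of operators}

For operators between Hermitian spaces we put $\ip{A}{B}=\tr(A^*B)$ and $\norm A^2=\ip AA$. The operator norm is $\norm A_\op$ and the trace norm is $\norm A_1$, so $\norm A^2\leq\norm A_\op\norm A_1$. Homogeneous operators of different degrees are orthogonal. The adjoint of $\ad X$, acting on $\End(V)$, is $\ad X^*$.

To a tuple $X=(X_1,\dots,X_r)$ in $\End(V)$ we attach
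\begin{align*}
M(X)&=\sum_a\norm{X_a}^2, & \Gamma(X)&=\bigl(\ip{X_a}{X_b}\bigr)_{a,b},\\
H(X)&=\sum_a[X_a,X_a^*], & E(X)&=\sum_{a,b}\norm{[X_a^*,X_b]}^2 .
\end{align*}
A \emph{unitary change} replaces $X_b$ by $\sum_aX_au_{ab}$, where $u$ is a unitary $r\times r$ matrix. It preserves $M$, $H$ and $E$, and it turns the Gram matrix $\Gamma$ into $u^*\Gamma u$.

\section{Commutators with adjoints}\label{sec:comm}

In this section we bound $E(X)$ from above and from below. Both bounds start from the following identities, which hold for arbitrary tuples.

\begin{lem}\label{lem:identity}
For every $Y\in\End(V)$ we have
\begin{equation}\label{eq:identity}
\sum_a\Bigl(\norm{[X_a^*,Y]}^2-\norm{[X_a,Y]}^2\Bigr)=\ip{Y}{[H(X),Y]}.
\end{equation}
Moreover, $E(X)=\norm{H(X)}^2+\sum_{a,b}\norm{[X_a,X_b]}^2$.
\end{lem}

\begin{proof}
Equation \eqref{eq:identity} follows from $\sum_a[\ad X_a,\ad X_a^*]=\ad H(X)$. Its right side equals $\tr(H(X)[Y,Y^*])$. Putting $Y=X_b$ and summing over $b$ gives the second statement.
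\end{proof}

\subsection{Upper bound}

The next lemma is where the small dimension of a Lie algebra is used. Taking the trace of a moment map over an invariant subspace is a familiar device from the theory of quiver representations \cite{King}. We apply it to the Lie algebra itself, regarded as an invariant subspace of $\End(V)$.

\begin{lem}\label{lem:upper}
Let $V$ be a graded Hermitian space. Let $\Ll\subseteq\End(V)$ be a Lie subalgebra of dimension at most $n$ which is spanned by homogeneous operators of positive degree. If $X$ is a tuple of homogeneous elements of $\Ll$, then
\[
E(X)\leq4n\,\norm{\Gamma(X)}_\op\,\norm{H(X)}_\op .
\]
\end{lem}

\begin{proof}
After a unitary change within each degree and the removal of zero entries, we may assume that the $X_a$ are nonzero and pairwise orthogonal. Extend the operators $X_a/\norm{X_a}$ to an orthonormal basis $\mathcal B$ of $\Ll$.

Let $P$ be the orthogonal projection of $\End(V)$ onto $\Ll$, and let $D_a=\ad X_a$. Since $\Ll$ is a Lie algebra, $D_aP=PD_aP$. Therefore $\norm{D_aP}=\norm{PD_a^*P}$, and
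\[
\norm{D_a^*P}^2-\norm{D_aP}^2=\norm{(1-P)D_a^*P}^2 .
\]
Summing \eqref{eq:identity} over $Y\in\mathcal B$ now gives
\begin{equation}\label{eq:leak}
\sum_a\sum_{Y\in\mathcal B}\norm{(1-P)[X_a^*,Y]}^2=\sum_{Y\in\mathcal B}\ip{Y}{[H(X),Y]}\leq2n\norm{H(X)}_\op .
\end{equation}
Let $w_a$ be the degree of $X_a$. If $w_a\geq w_b$, then $[X_a^*,X_b]$ has degree $w_b-w_a\leq0$, so it is orthogonal to $\Ll$. Since $\norm{X_b}^2\leq\norm{\Gamma(X)}_\op$, we deduce from \eqref{eq:leak} that
\[
\sum_{w_a\geq w_b}\norm{[X_a^*,X_b]}^2\leq2n\,\norm{\Gamma(X)}_\op\,\norm{H(X)}_\op .
\]
Finally, $[X_b^*,X_a]$ is the adjoint of $[X_a^*,X_b]$, so the left side is at least $E(X)/2$.
\end{proof}

\subsection{Lower bound}

A nonzero nilpotent matrix is not normal. Quantitatively, an inequality of Henrici \cite{Henrici} gives $\norm X^2\leq N^{3/2}\norm{[X^*,X]}$ for a nilpotent $N\times N$ matrix $X$. We need a version for graded tuples. Up to a logarithm, it gains the factor $M(X)/\norm{\Gamma(X)}_\op$, which measures how many independent matrices the tuple contains.

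\begin{lem}\label{lem:lower}
Let $V$ be a graded Hermitian space of dimension at most $N$, where $N\geq1$. Let $X$ be a tuple of homogeneous operators with degrees $w_a\in[1,3]$. Write $M=M(X)$, $E=E(X)$ and $\gamma=\norm{\Gamma(X)}_\op$. Then
\[
M^2\leq96\,\gamma\,N^{3/2}E^{1/2}\log(12N)+NE .
\]
\end{lem}

\begin{proof}
We estimate the real number $T=\sum_{a,b}\ip{X_bX_a}{X_aX_b}$ from both sides.

\smallskip\noindent\emph{Step 1: a lower bound for $T$.}
Let $A=\sum_aX_a^*X_a$ and $A'=\sum_aX_aX_a^*$. Then $A'-A=H(X)$ and $\sum_{a,b}\norm{[X_a,X_b]}^2=2\tr(AA')-2T$. By Lemma~\ref{lem:identity},
\[
\norm{A+A'}^2=4\tr(AA')+\norm{H(X)}^2\leq4T+2E .
\]
Since $\tr(A+A')=2M$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:Tlower}
M^2/N\leq T+E/2 .
\end{equation}

\noindent\emph{Step 2: a Fourier integral bounding $T$.}
Choose an orthonormal basis of $V$ consisting of homogeneous vectors, with degrees $v_j$, and put
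\[
K(ij,pq)=\sum_aX_a(i,j)\,\overline{X_a(p,q)} .
\]
Expanding the matrix products gives $T=\sum_{i,j,p,q}K(ij,pq)\,K(jq,ip)$. In a nonzero term, some $X_b(j,q)$ and some $X_a(p,q)$ are nonzero. Hence $|v_j-v_q|\leq3$ and $|v_q-v_p|\leq3$. By Cauchy--Schwarz,
\begin{equation}\label{eq:TK}
T\leq\sum_{\substack{i,j,p,q\\ |v_j-v_q|\leq3}}|K(ij,pq)|^2 .
\end{equation}
For $\xi\in\R$ let $U_\xi=\diag(e^{\ii\xi v_j})$, and let $\Gamma_\xi$ be the $r\times r$ matrix with entries $\tr(X_a^*X_bU_\xi)$. Expanding once more, we find
\[
\norm{\Gamma_\xi}^2=\sum_{i,j,p,q}|K(ij,pq)|^2\,e^{\ii\xi(v_j-v_q)} .
\]
The Fej\'er kernel $\int_{-1}^1(1-|\xi|)e^{\ii\xi t}\,d\xi=\bigl(\sin(t/2)/(t/2)\bigr)^2$ is nonnegative, and it is at least $1/3$ for $|t|\leq3$. So \eqref{eq:TK} implies
\begin{equation}\label{eq:Tupper}
T\leq3\int_{-1}^1\norm{\Gamma_\xi}^2\,d\xi .
\end{equation}

\noindent\emph{Step 3: the norms of $\Gamma_\xi$.}
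Let $J\colon\C^r\to\End(V)$ send the $a$-th unit vector to $X_a$. Then $\Gamma_\xi=J^*R_\xi J$, where $R_\xi$ is the unitary operator $Y\mapsto YU_\xi$. As $\norm J_\op^2=\gamma$ and $\norm J^2=M$, we have
\begin{equation}\label{eq:trivial}
\norm{\Gamma_\xi}_\op\leq\gamma\qquad\text{and}\qquad\norm{\Gamma_\xi}_1\leq M .
\end{equation}

Away from $\xi=0$ there is a second bound on the trace norm. For $B\in\End(V)$ let $C(B)$ be the $r\times r$ matrix whose $(a,b)$ entry is $\tr([X_b,X_a^*]B)$. Suppose first that $B$ is Hermitian with $\norm B_\op\leq1$. Then $C(B)$ is Hermitian, and a unitary change of $X$ makes it diagonal. Split the changed tuple into two subtuples $X^+$ and $X^-$ according to the signs of the diagonal entries. Lemma~\ref{lem:identity}, which does not require homogeneity, shows that $\norm{H(X^\pm)}^2\leq E(X^\pm)\leq E$. Consequently
\[
\norm{C(B)}_1=\tr\bigl(H(X^+)B\bigr)-\tr\bigl(H(X^-)B\bigr)\leq2\sqrt{NE} .
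\]
Applying this to $\diag(\cos\xi v_j)$ and $\diag(\sin\xi v_j)$, we get $\norm{C(U_\xi)}_1\leq4\sqrt{NE}$.

For the original tuple we have $U_\xi X_b=e^{\ii\xi w_b}X_bU_\xi$, and therefore
\[
C(U_\xi)=\Gamma_\xi\cdot\diag(e^{\ii\xi w_b}-1).
\]
If $0<|\xi|\leq1$, then $|e^{\ii\xi w_b}-1|\geq|\xi|/2$ because $1\leq w_b\leq3$. Thus
\begin{equation}\label{eq:decay}
\norm{\Gamma_\xi}_1\leq8\sqrt{NE}\,/\,|\xi| .
\end{equation}

\noindent\emph{Step 4: conclusion.}
By \eqref{eq:trivial}, the integrand in \eqref{eq:Tupper} is at most $\gamma\norm{\Gamma_\xi}_1$. We bound the trace norm by \eqref{eq:trivial} for $|\xi|\leq1/(12N)$ and by \eqref{eq:decay} otherwise. This gives
\[
T\leq\frac{\gamma M}{2N}+48\,\gamma\sqrt{NE}\,\log(12N).
\]
Since $\gamma\leq\tr\Gamma(X)=M$, the lemma follows by comparison with \eqref{eq:Tlower}.
\end{proof}

\section{Large ideals of small class}\label{sec:ideal}

All spaces in this section are complex.

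\subsection{Optimal filtrations}

Let $\Lg\subseteq\End(V)$ be a Lie algebra of nilpotent operators. We use the two continuously differentiable functions
\[
\varphi(t)=\sqrt{1+t^2}-1\qquad\text{and}\qquad\theta(t)=\tfrac14\max\{3-t,0\}^2 .
\]
The first satisfies $|\varphi'(t)|<1$ and $|t|-1\leq\varphi(t)\leq t\varphi'(t)$. The second is nonincreasing, exceeds $1$ for $t<1$, and vanishes for $t\geq3$. Also $|\theta'(t)|\leq1$ for $t\geq1$.

Consider a pair consisting of a subalgebra $\Lh\subseteq\Lg$ and a filtration of $V$. Let $v_i$ be the weights of $V$, and let $w_a$ be the weights of the filtration which $\Lh$ inherits from $\End(V)$. For a parameter $m>0$, the \emph{$m$-cost} of the pair is
\begin{equation}\label{eq:cost}
\frac1m\sum_i\varphi(v_i)+\sum_a\theta(w_a)+\dim\Lg/\Lh .
\end{equation}
A pair of least $m$-cost is called \emph{$m$-optimal}.

To bound the cost from above, one need not know the weights of $\Lh$ exactly. Take an adapted basis of $V$, any basis $(x_a)$ of $\Lh$, and any real numbers $w_a$ such that
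\begin{equation}\label{eq:feasible}
v_i-v_j\geq w_a\qquad\text{whenever }x_a(i,j)\neq0 .
\end{equation}
Then $\dim\Lh^t\geq\#\{a : w_a\geq t\}$ for all $t$. Since $\theta$ is nonincreasing, the value of \eqref{eq:cost} at these numbers is at least the cost of the pair.

\begin{lem}\label{lem:exist}
For every $m>0$ there is an $m$-optimal pair. In every such pair, all weights of $\Lh$ are at least $1$.
\end{lem}

\begin{proof}
By the preceding remark, it suffices to minimize \eqref{eq:cost} over all subalgebras $\Lh$, all bases of $V$ and $\Lh$, and all real vectors $(v,w)$ which satisfy \eqref{eq:feasible} and $w_a\leq3$. The subalgebra and the bases enter only through $\dim\Lh$ and the pattern of nonzero entries $x_a(i,j)$. There are finitely many patterns. Each defines a closed set of vectors $(v,w)$ on which \eqref{eq:cost} is continuous and has bounded sublevel sets. So the minimum is attained.

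The subspace $\Lh^1$ is a subalgebra. Passing from $\Lh$ to $\Lh^1$ replaces each term $\theta(w_a)$ with $w_a<1$ by the smaller number $1$. Hence an optimal pair has no such terms.
\end{proof}

Optimality can be converted into a statement about norms. The following is a variant of the Kempf--Ness theorem \cite{KN}. Since our weights are real and we only need an approximate solution, we give a direct proof.

\begin{lem}\label{lem:balanced}
Take an $m$-optimal pair, and let $v_i$ be the weights of $V$. There are a structure of graded Hermitian space on $V$, a Lie algebra $\Ll\subseteq\End(V)$ of dimension at most $\dim\Lg$ spanned by homogeneous operators of positive degree, and a tuple $X$ of homogeneous elements of $\Ll$ with degrees in $[1,3]$, such that
\[
\norm{H(X)}_\op\leq1,\qquad\norm{\Gamma(X)}_\op\leq2m,\qquad\sum_i\varphi(v_i)\leq3M(X).
\]
\end{lem}

\begin{proof}
Choose an adapted basis of $V$. Declare it to be orthonormal and its $i$-th vector to be homogeneous of degree $v_i$. Let $\Ll_t$ be the space of degree $t$ components of the elements of $\Lh^t$, so that $\Ll_t\cong\Lh^t/\Lh^{>t}$. Then $\Ll=\bigoplus_t\Ll_t$ is a Lie subalgebra of $\End(V)$ of dimension $\dim\Lh$. By Lemma~\ref{lem:exist}, only degrees $t\geq1$ occur.

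Let $Y=(Y_1,\dots,Y_r)$ be a homogeneous basis of $\Ll_{<3}=\bigoplus_{t<3}\Ll_t$, with degrees $w_1,\dots,w_r$. Put
\[
h_i=\varphi'(v_i)\in(-1,1)\qquad\text{and}\qquad m_a=-m\,\theta'(w_a)\in(0,m].
\]

\noindent\emph{Step 1: the first-order condition.}
We claim that for all real numbers $v_i'$ and $w_1',\dots,w_r'$,
\begin{equation}\label{eq:firstorder}
\Bigl(v_i'-v_j'\geq w_a'\text{ whenever }Y_a(i,j)\neq0\Bigr)\quad\Longrightarrow\quad\sum_ih_iv_i'\geq\sum_am_aw_a' .
\end{equation}
Extend $Y$ to a homogeneous basis of $\Ll$, and put $w_a'=\min_{i,j}(v_i'-v_j')$ for the new indices. Lift each $Y_a$ to some $x_a\in\Lh^{w_a}$. These lifts form a basis of $\Lh$. If $x_a(i,j)\neq0$, then either $Y_a(i,j)\neq0$ and $v_i-v_j=w_a$, or else $v_i-v_j>w_a$. Hence $(v+\eps v',w+\eps w')$ satisfies \eqref{eq:feasible} for all small $\eps>0$. By optimality, the derivative of \eqref{eq:cost} at $\eps=0$ is nonnegative. The new indices do not contribute, because $\theta'(t)=0$ for $t\geq3$. This proves \eqref{eq:firstorder}.

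The argument applies equally to every homogeneous basis of $V$ and every homogeneous basis of $\Ll_{<3}$. Taking $(v',w')=(-v,-w)$, we obtain
\begin{equation}\label{eq:scaling}
\sum_i\varphi(v_i)\leq\sum_ih_iv_i\leq\sum_am_aw_a .
\end{equation}
If $r=0$, the empty tuple therefore has the required properties. From now on let $r>0$. Then the right side of \eqref{eq:scaling} is strictly less than $3\sum_am_a$.

\smallskip\noindent\emph{Step 2: a function which is bounded below.}
Grade $\C^r$ by giving the $a$-th unit vector degree $w_a$. Let $\mathcal G$ be the group of pairs $\sigma=(g,k)$ of grading-preserving automorphisms of $V$ and of $\C^r$, with blocks $g_t$ and $k_t$. It acts on tuples by $(\sigma Y)_a=\sum_bk_{ab}\,gY_bg^{-1}$. Define
\[
f(\sigma)=M(\sigma Y)-\sum_t\varphi'(t)\log|\det g_t|^2+\sum_tm\,\theta'(t)\log|\det k_t|^2 .
\]
We show that $f$ is bounded below. Let $\mathcal K\subseteq\mathcal G$ be the compact subgroup of unitary pairs. By the singular value decomposition, $\sigma=u'\delta u$ with $u,u'\in\mathcal K$ and $\delta=(\diag(e^{p_i/2}),\diag(e^{q_a/2}))$ for some real $p_i$ and $q_a$. Then
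\[
f(\sigma)=\sum_{a,i,j}|(uY)_a(i,j)|^2\,e^{p_i-p_j+q_a}-\sum_ih_ip_i-\sum_am_aq_a .
\]
Fix $u_0\in\mathcal K$, and let $S$ be the set of triples $(a,i,j)$ with $(u_0Y)_a(i,j)\neq0$. The entries of $u_0Y$ are the entries of a homogeneous basis of $\Ll_{<3}$ with respect to a homogeneous basis of $V$. So \eqref{eq:firstorder} holds for them. By Farkas' lemma there are $\lambda_{aij}\geq0$ such that
\[
\sum_ih_iv_i'-\sum_am_aw_a'=\sum_{(a,i,j)\in S}\lambda_{aij}(v_i'-v_j'-w_a')
\]
identically in $v'$ and $w'$. There are also a number $c>0$ and a neighbourhood of $u_0$ on which $|(uY)_a(i,j)|^2\geq c$ for all $(a,i,j)\in S$. Substituting $v'=p$ and $w'=-q$, we get for $u$ in this neighbourhood
\[
f(\sigma)\geq\sum_{(a,i,j)\in S}\ \inf_{z\in\R}\,\bigl(ce^z-\lambda_{aij}z\bigr)>-\infty .
\]
Finitely many such neighbourhoods cover $\mathcal K$, so $f$ is bounded below.

\smallskip\noindent\emph{Step 3: almost critical points.}
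Give $\mathcal G$ a right-invariant Riemannian metric. It is complete. For $\eps>0$, the function $f+\eps\operatorname{dist}(\,\cdot\,,1)$ therefore attains its minimum at some $\sigma=(g,k)$, and the gradient of $f$ at $\sigma$ has length at most $\eps$. Put $X=\sigma Y$.

Let $A$ and $B$ be grading-preserving Hermitian operators on $V$ and $\C^r$. The derivative of $f$ along the curve $s\mapsto(e^{sA/2},e^{sB/2})\sigma$ at $s=0$ is
\[
\tr\Bigl(A\bigl(H(X)-\diag(h_i)\bigr)\Bigr)+\tr\Bigl(B^{\mathsf T}\bigl(\Gamma(X)-\diag(m_a)\bigr)\Bigr).
\]
The speed of this curve does not depend on $\sigma$. Moreover, $H(X)$ and $\Gamma(X)$ are themselves Hermitian and grading-preserving. It follows that $H(X)\to\diag(h_i)$ and $\Gamma(X)\to\diag(m_a)$ as $\eps\to0$. In particular $M(X)\to\sum_am_a$.

For small $\eps$, the three required inequalities now follow from $|h_i|<1$, from $m_a\leq m$, and from the strict bound after \eqref{eq:scaling}. The $X_a$ are homogeneous of degree $w_a$ and lie in $g\Ll g^{-1}$, which we take as the Lie algebra of the statement.
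\end{proof}

\subsection{Bounding the cost}

Fix an integer $n\geq1$. For real $N>0$ we put
\[
\rho(N)=N^{1/2}\,n^{1/4}\,\bigl(\log(12n)\bigr)^{1/2}.
\]

\begin{prop}\label{prop:average}
Let $\Lg\subseteq\End(V)$ be a Lie algebra of nilpotent operators with $\dim\Lg\leq n$ and $\dim V\leq N$, where $\sqrt n\leq N\leq n$. There are a subalgebra $\Lh$ of codimension at most $400\rho(N)$ and a filtration of $V$ with weights $v_i$ such that
\[
\Lh V^t\subseteq V^{t+1}\quad\text{for all }t,\qquad\text{and}\qquad\sum_i|v_i|\leq73N\rho(N).
\]
\end{prop}

\begin{proof}
Write $\rho=\rho(N)$ and note that $\rho\geq1$. For each $m\geq N$ choose an $m$-optimal pair. Let $\psi(m)$ be its $m$-cost, and let $Q(m)=\sum_i\varphi(v_i)$.

Let $X$ be the tuple from Lemma~\ref{lem:balanced}. Lemma~\ref{lem:upper} gives $E(X)\leq8mn$. We insert this into Lemma~\ref{lem:lower} and use $mN\geq n$:
\[
M(X)^2\leq192\,mN^{3/2}(8mn)^{1/2}\log(12n)+8mNn\leq576\,(mN)^{3/2}n^{1/2}\log(12n).
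\]
Since $Q(m)\leq3M(X)$, it follows that
\begin{equation}\label{eq:Q}
Q(m)/m\leq72\,(N/m)^{1/4}\rho .
\end{equation}

This controls only the first term of the cost. To control the others we vary $m$. Evaluating the $m$-cost of the $2m$-optimal pair shows that
\[
\psi(m)\leq\psi(2m)+Q(2m)/(2m).
\]
Furthermore, $\psi(m)\to0$ as $m\to\infty$. Indeed, by Engel's theorem $\Lg$ is strictly lower triangular in some basis. For $\Lh=\Lg$ and $v_i=3i$, only the first term of \eqref{eq:cost} is nonzero. Hence \eqref{eq:Q} gives
\[
\psi(N)\leq\sum_{j\geq1}\frac{Q(2^jN)}{2^jN}\leq72\rho\sum_{j\geq1}2^{-j/4}\leq400\rho .
\]

Now take the $N$-optimal pair. Its subalgebra has codimension at most $\psi(N)$, and $\Lh V^t\subseteq V^{t+1}$ by Lemma~\ref{lem:exist}. Finally, $\sum_i|v_i|\leq Q(N)+N\leq73N\rho$.
\end{proof}

Proposition~\ref{prop:average} bounds the weights only on average. We deal with the few large weights by induction. For an $\Lh$-module $V$, let $\ind(\Lh,V)$ be the least $q\geq0$ such that every product of $q$ elements of $\Lh$ annihilates $V$. For a submodule $W$ we have $\ind(\Lh,V)\leq\ind(\Lh,W)+\ind(\Lh,V/W)$.

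\begin{prop}\label{prop:index}
Let $\Lg\subseteq\End(V)$ be a Lie algebra of nilpotent operators with $\dim\Lg\leq n$ and $\dim V\leq N$, where $0<N\leq n$. Then $\Lg$ has a subalgebra $\Lh$ such that $\dim\Lg/\Lh$ and $\ind(\Lh,V)$ are both at most $5000\rho(N)$.
\end{prop}

\begin{proof}
If $N<\sqrt n$, we take $\Lh=\Lg$, since $\ind(\Lg,V)\leq N\leq\rho(N)$ by Engel's theorem. So let $N\geq\sqrt n$, and assume inductively that the statement holds for $N/16$. Write $\rho=\rho(N)$, so that $\rho(N/16)=\rho/4$.

Take a subalgebra $\Lh_0$ and a filtration as in Proposition~\ref{prop:average}, and put $L=1200\rho$. Then $V\supseteq V^{-L}\supseteq V^{>L}$ is a chain of $\Lh_0$-submodules, and
\[
\ind(\Lh_0,V^{-L}/V^{>L})\leq2L+1\leq2500\rho .
\]
The dimension of $V'=V/V^{-L}\oplus V^{>L}$ is the number of $i$ with $|v_i|>L$. This is at most $73N/1200\leq N/16$. We apply the induction hypothesis to the image of $\Lh_0$ in $\End(V')$ and take the preimage of the resulting subalgebra. This gives $\Lh\subseteq\Lh_0$ such that $\dim\Lh_0/\Lh$ and $\ind(\Lh,V')$ are at most $1250\rho$. Then
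\[
\dim\Lg/\Lh\leq400\rho+1250\rho\qquad\text{and}\qquad\ind(\Lh,V)\leq2500\rho+2\cdot1250\rho .\qedhere
\]
\end{proof}

From now on let
\[
s(n)=5000\,n^{3/4}\bigl(\log(12n)\bigr)^{1/2}.
\]

\begin{thm}\label{thm:ideal}
Every complex nilpotent Lie algebra $\Lg$ of dimension $n\geq1$ has an ideal whose codimension and nilpotency class are both at most $s(n)$.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:index} with $N=n$ to $\ad\Lg\subseteq\End(\Lg)$. The preimage in $\Lg$ of the resulting subalgebra has codimension and class at most $s(n)$. Let $d$ be its dimension.

We pass from a subalgebra to an ideal by an observation which Moens \cite{Moens} attributes to Kostant. The $d$-dimensional subalgebras of class at most $s(n)$ form a nonempty closed subset of a Grassmannian. The connected unipotent group $\exp(\ad\Lg)$ acts on this set, and by Borel's theorem it has a fixed point. A fixed point is an ideal.
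\end{proof}

\section{General upper bounds for matrix embeddings}\label{sec:emb}

For complex nilpotent Lie algebras, Theorem~\ref{thm:ideal} and the bound of Moens quoted in the introduction already give a subexponential representation. For groups we need a construction over $\Q$, and for arbitrary Lie algebras we need one which is compatible with derivations. We obtain both from a canonical filtration, in the way that Kempf \cite{Kempf} obtains rationality from uniqueness.

\subsection{A canonical filtration}

A filtration of a Lie algebra $\Lg$ is a \emph{Lie filtration} if $[\Lg^s,\Lg^t]\subseteq\Lg^{s+t}$ for all $s,t$. For an adapted basis $e_1,\dots,e_n$ with weights $\nu_i$, this means that
\begin{equation}\label{eq:lie}
\nu_l\geq\nu_i+\nu_j\qquad\text{whenever $e_l$ occurs in $[e_i,e_j]$.}
\end{equation}
Given two Lie filtrations, we may choose a common adapted basis and form any nonnegative linear combination of the two weight vectors. By \eqref{eq:lie}, the result is again a Lie filtration.

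We call a Lie filtration \emph{positive} if all its weights are positive. Its \emph{height} is then $h=\max_i\nu_i$, and its \emph{size} is the number of $\alpha\in\N^n$ with $\sum_i\alpha_i\nu_i\leq h$. Put
\[
\beta(n)=e^2\,(2n)^{2s(n)}=\exp\bigl(\Oh(n^{3/4}\log^{3/2}n)\bigr).
\]

\begin{prop}\label{prop:canonical}
Let $\Lg$ be a nilpotent Lie algebra of dimension $n\geq1$ over a field $F$ of characteristic zero. Then $\Lg$ has a positive Lie filtration of size at most $\beta(n)$ which is stable under all derivations.
\end{prop}

\begin{proof}
For a positive Lie filtration define
\[
\kappa=\max_i\nu_i-\sum_i\log(1-e^{-\nu_i}).
\]
Its size is at most $\sum_{\alpha\in\N^n}\exp(h-\sum_i\alpha_i\nu_i)=e^\kappa$.

Suppose first that $F=\C$, and let $\La$ be an ideal as in Theorem~\ref{thm:ideal}. Following \cite{Moens}, we combine two Lie filtrations. The first has $\Lg$ in degree $0$ and the $j$-th term of the lower central series of $\La$ in degree $j\geq1$. Its weights $\nu_i'$ are integers between $0$ and $s(n)$, and at most $s(n)$ of them vanish. The second is the lower central series of $\Lg$, with weights $1\leq\nu_i''\leq n$. On a common adapted basis put
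\[
\nu_i=\log(2n)\,\nu_i'+\nu_i''/n .
\]
This is a positive Lie filtration of height at most $s(n)\log(2n)+1$. The term $-\log(1-e^{-\nu_i})$ is at most $1/n$ if $\nu_i'\geq1$, and at most $\log(2n)$ if $\nu_i'=0$. Hence
\[
\kappa\leq2s(n)\log(2n)+2=\log\beta(n).
\]

The function $\kappa$ attains a minimum on the set of positive Lie filtrations. Indeed, only finitely many systems of inequalities \eqref{eq:lie} arise, and $\kappa$ has compact sublevel sets in $(0,\infty)^n$. The minimizing filtration is unique. For if there were two, we could average their weights on a common adapted basis, and $\kappa$ is strictly convex.

By uniqueness, the minimizing filtration is stable under every linear or semilinear automorphism of the Lie algebra $\Lg$. In particular it is stable under $\exp(tD)$ for every derivation $D$ and every $t\in\C$, and hence under $D$.

Now let $F$ be arbitrary. The structure constants of $\Lg$ generate a subfield $F_0$ which embeds into $\C$, and $\Lg=\Lg_0\otimes_{F_0}F$ for a Lie algebra $\Lg_0$ over $F_0$. The terms of the minimizing filtration of $\Lg_0\otimes_{F_0}\C$ are stable under $\Aut(\C/F_0)$. Their reduced echelon bases are therefore fixed by this group, whose fixed field is $F_0$. So the filtration comes from a filtration of $\Lg_0$, which is stable under $\Der(\Lg_0)$. Since $\Der(\Lg)=\Der(\Lg_0)\otimes_{F_0}F$, extending scalars to $F$ finishes the proof.
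\end{proof}

\subsection{Lie algebras}

We reduce to the nilpotent case by the following embedding theorem. It goes back to Mal'cev and Neretin \cite{Neretin}, and in this form it is proved in \cite[Section~3.3]{Zozaya}.

\begin{lem}[\cite{Neretin,Zozaya}]\label{lem:split}
Every finite-dimensional Lie algebra $\Lg$ over a field of characteristic zero is a subalgebra of a semidirect product $\Ln\rtimes\Ls$. Here $\Ln$ is nilpotent, contains the nilradical of $\Lg$, and has the same dimension as the solvable radical of $\Lg$.
\end{lem}

\begin{thm}\label{thm:ado}
Let $\Lg$ be a Lie algebra of dimension $n\geq1$ over a field of characteristic zero. Then
\[
\mu(\Lg)\leq n+\beta(n)=\exp\bigl(\Oh(n^{3/4}\log^{3/2}n)\bigr).
\]
\end{thm}

\begin{proof}
We use Birkhoff's construction as in \cite{BM,Zozaya}, with the lower central series replaced by the filtration of Proposition~\ref{prop:canonical}. Embed $\Lg$ into $\Ln\rtimes\Ls$ by Lemma~\ref{lem:split}. The centre of $\Lg$ lies in $\Ln$, and it is the kernel of the adjoint representation of $\Lg$. So it suffices to find a module for $\Ln\rtimes\Ls$ of dimension at most $\beta(n)$ on which $\Ln$ acts faithfully. We may assume $\Ln\neq0$.

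Apply Proposition~\ref{prop:canonical} to $\Ln$. Let $e_1,\dots,e_d$ be an adapted basis with weights $\nu_i$, and let $h$ be the height. In the enveloping algebra $U(\Ln)$, let $I$ be the span of all products $e_{i_1}\cdots e_{i_q}$ of total weight $\nu_{i_1}+\dots+\nu_{i_q}>h$. This is an ideal. It is stable under the derivations of $\Ln$, because they preserve the filtration.

By \eqref{eq:lie}, reordering a product never creates terms of smaller total weight. So $I$ is spanned by the ordered monomials of weight greater than $h$. By the Poincar\'e--Birkhoff--Witt theorem, the ordered monomials of weight at most $h$ form a basis of $U(\Ln)/I$. There are at most $\beta(d)\leq\beta(n)$ of them, and they include $e_1,\dots,e_d$.

Let $\Ln$ act on $U(\Ln)/I$ by left multiplication and $\Ls$ by derivations. This defines a module for $\Ln\rtimes\Ls$, and no nonzero element of $\Ln$ annihilates $1$.
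\end{proof}

\subsection{Torsion-free nilpotent groups}

Gul and Wei\ss\ \cite{GW} bound Nickel's embedding through the weights of the multiplication polynomials, using the weights given by the lower central series. The same approach works for every positive Lie filtration.

\begin{thm}\label{thm:groups}
Let $G$ be a $\tau$-group of Hirsch length $n\geq1$. Then $G$ embeds into $\UTZ{N}$ for some
\[
N\leq\beta(n)=\exp\bigl(\Oh(n^{3/4}\log^{3/2}n)\bigr).
\]
Moreover, $G$ has a Mal'cev basis for which Nickel's embedding has dimension at most $\beta(n)$.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:canonical} to the rational Lie algebra $\Lg$ of $G$. Choose an adapted basis $e_1,\dots,e_n$ with weights $\nu_1\leq\dots\leq\nu_n=h$, and let $\Lg_i$ be the span of $e_i,\dots,e_n$. The weights are positive, so $[\Lg,\Lg_i]\subseteq\Lg_{i+1}$. Hence the groups $G_i=G\cap\exp\Lg_i$ form a central series.

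The factor $G_i/G_{i+1}$ is a nontrivial finitely generated subgroup of $\Lg_i/\Lg_{i+1}\cong\Q$, so it is infinite cyclic. Lifting generators gives a Mal'cev basis $(a_1,\dots,a_n)$. The elements $\log a_i$ form an adapted basis with the same weights, and we may assume $e_i=\log a_i$.

Give the variables $x_i$ and $y_i$ the weight $\nu_i$. Let $P_t\subseteq\Q[x,y]$ be the span of the monomials of weight at most $t$. We claim that $q_i\in P_{\nu_i}$. By \eqref{eq:lie},
\[
\Lm=\bigoplus_iP_{\nu_i}\,e_i\subseteq\Q[x,y]\otimes\Lg
\]
is a nilpotent Lie algebra over $\Q$. It is therefore a group under the Baker--Campbell--Hausdorff product $*$. If the first nonzero coordinate of $z\in\Lm$ is $p\,e_i$, then $(-p\,e_i)*z$ involves only $e_{i+1},\dots,e_n$. By induction, every $z\in\Lm$ has the form $(p_1e_1)*\dots*(p_ne_n)$ with $p_i\in P_{\nu_i}$. For
\[
z=(x_1e_1)*\dots*(x_ne_n)*(y_1e_1)*\dots*(y_ne_n)
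\]
the $p_i$ are the multiplication polynomials. This proves the claim.

Let $W=P_h\cap\Q[x]$. Its dimension $N$ is the size of the filtration, so $N\leq\beta(n)$. An element of $G$ acts on polynomials by a substitution $x_i\mapsto q_i(x,b)$ with $b\in\Z^n$. By the claim, $W$ is a $G$-module. It contains the coordinate functions, hence also Nickel's module. In particular it is faithful, and the second statement follows.

It remains to find a unitriangular integral form of $W$. Since $q_i(x,0)=x_i$, every monomial of $q_i-x_i$ contains some $y_j$. So all monomials of $q_i(x,b)-x_i$ have weight less than $\nu_i$. Thus, ordering the monomials in $W$ by weight gives a complete $G$-invariant flag with trivial action on the factors.

The polynomials in $W$ which take integer values on $\Z^n$ form a $G$-invariant subgroup $W_\Z$. It spans $W$, and evaluation at finitely many suitable points embeds it into some $\Z^k$. Hence it is a lattice of rank $N$. A basis of $W_\Z$ compatible with the flag gives an embedding of $G$ into $\UTZ{N}$.
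\end{proof}

The following example, a form of the familiar appearance of partitions for filiform Lie algebras \cite{Burde}, shows that the exponent $3/4$ in Proposition~\ref{prop:canonical} cannot be lowered below $1/2$.

\begin{example}\label{ex:witt}
Let $\Lg$ have the basis $e_1,\dots,e_n$ with $[e_i,e_j]=(j-i)e_{i+j}$, where $e_l=0$ for $l>n$. Take any positive Lie filtration, and let $h$ be its height. Its terms are ideals, and $\ad e_1$ acts on the span of $e_2,\dots,e_n$ as a single Jordan block. So $e_2,\dots,e_n$ is an adapted basis of this span, with weights $\nu_2,\dots,\nu_n$, and it extends to an adapted basis of $\Lg$.

If $\sqrt n\geq i_1>\dots>i_q\geq2$, then the left-normed bracket of $e_{i_1},\dots,e_{i_q}$ is nonzero. Hence $\nu_{i_1}+\dots+\nu_{i_q}\leq h$. The size of the filtration is therefore at least $2^{\lfloor\sqrt n\rfloor-1}$.
\end{example}

\section{Open Questions}\label{sec:open}

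Our results exclude exponential growth of the smallest faithful representation, but they do not determine the true rate of growth. Example~\ref{ex:witt} limits only the method. The Lie algebra there is positively graded, so it has a faithful module of dimension $n+1$.
\begin{itemize}
\item Does every nilpotent Lie algebra of dimension $n$ have an ideal whose class and codimension are $n^{1/2+o(1)}$? By Section~\ref{sec:emb}, this would give the bound $\exp(n^{1/2+o(1)})$ in Theorems~\ref{thm:ado} and~\ref{thm:groups}.
\item Is $\mu(\Lg)$ bounded by a quasi-polynomial function of $\dim\Lg$?
\end{itemize}
The proof of Theorem~\ref{thm:ideal} uses Hermitian metrics, and it gives no efficient way to find the filtrations involved. This leaves two further questions.
\begin{itemize}
\item Does Theorem~\ref{thm:ideal} hold over every field? Does every group of order $p^n$ have a normal subgroup of class $o(n)$ and index $p^{o(n)}$?
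\item Can a Mal'cev basis as in Theorem~\ref{thm:groups} be computed in polynomial time from an arbitrary Mal'cev presentation?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Benoist} Y.~Benoist. Une nilvari\'et\'e non affine. \emph{J. Differential Geom.} 41 (1995), 21--52.

\bibitem{Birkhoff} G.~Birkhoff. Representability of Lie algebras and Lie groups by matrices. \emph{Ann. of Math.} 38 (1937), 526--532.

\bibitem{Burde} D.~Burde. A refinement of Ado's theorem. \emph{Arch. Math.} 70 (1998), 118--127.

\bibitem{BG} D.~Burde and F.~Grunewald. Modules for certain Lie algebras of maximal class. \emph{J. Pure Appl. Algebra} 99 (1995), 239--254.

\bibitem{BM} D.~Burde and W.~A.~Moens. Faithful Lie algebra modules and quotients of the universal enveloping algebra. arXiv:1006.2062.

\bibitem{deGraaf} W.~A.~de Graaf. Constructing faithful matrix representations of Lie algebras. In \emph{Proceedings of ISSAC 1997}, 54--59.

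\bibitem{GW} F.~Gul and A.~Wei\ss. On the dimension of matrix embeddings of torsion-free nilpotent groups. arXiv:1606.02247.

\bibitem{HKKP} F.~Haiden, L.~Katzarkov, M.~Kontsevich and P.~Pandit. Semistability, modular lattices, and iterated logarithms. arXiv:1706.01073.

\bibitem{Henrici} P.~Henrici. Bounds for iterates, inverses, spectral variation and fields of values of non-normal matrices. \emph{Numer. Math.} 4 (1962), 24--40.

\bibitem{Jennings} S.~A.~Jennings. The group ring of a class of infinite nilpotent groups. \emph{Canad. J. Math.} 7 (1955), 169--187.

\bibitem{Kempf} G.~Kempf. Instability in invariant theory. \emph{Ann. of Math.} 108 (1978), 299--316.

\bibitem{KN} G.~Kempf and L.~Ness. The length of vectors in representation spaces. In \emph{Algebraic Geometry}, Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem{King} A.~D.~King. Moduli of representations of finite dimensional algebras. \emph{Quart. J. Math.} 45 (1994), 515--530.

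\bibitem{Lauret} J.~Lauret. On the moment map for the variety of Lie algebras. arXiv:math/0206046.

\bibitem{Moens} W.~A.~Moens. Representing Lie algebras using approximations with nilpotent ideals. arXiv:1703.00338.

\bibitem{Neretin} Yu.~A.~Neretin. A construction of finite-dimensional faithful representation of Lie algebra. \emph{Rend. Circ. Mat. Palermo (2) Suppl.} 71 (2003), 159--161.

\bibitem{Nickel} W.~Nickel. Matrix representations for torsion-free nilpotent groups by Deep Thought. \emph{J. Algebra} 300 (2006), 376--383.

\bibitem{Segal} D.~Segal. \emph{Polycyclic Groups}. Cambridge University Press, 1983.

\bibitem{Zozaya} A.~Zozaya. A remark on Ado's theorem for principal ideal domains. \emph{J. Lie Theory} 34 (2024), 531--540. arXiv:2310.09867.

\end{thebibliography}

\end{document}
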